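\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\an}{{\rm an}}
\newcommand{\rig}{{\rm rig}}
\newcommand{\vp}{\varphi}
\newcommand{\vpi}{\varpi}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ext}{Ext}
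\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}

\title[Banach space representations without unitarity]{$p$-adic Banach space representations of $GL_2(\Qp)$ and $SL_2(\Qp)$ without unitarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be an absolutely irreducible admissible $p$-adic Banach space representation of $GL_2(\Qp)$ or $SL_2(\Qp)$ which has an infinitesimal character but is not assumed to be unitary. We prove that, if this character is not that of a finite-dimensional representation, then $\Pi$ is a continuous principal series or is unitary up to twist. Together with the $p$-adic local Langlands correspondence, this classifies all such $\Pi$. For the remaining infinitesimal characters we show that any further representation, or its dual, contains a locally algebraic discrete series. Further representations do exist: every supercuspidal representation of $PGL_2(\Qp)$ has irreducible admissible non-unitary completions attached to irreducible Galois representations of every even dimension.
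\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\addtocounter{subsection}{1}

In this paper we remove the unitarity hypothesis from the classification of the absolutely irreducible admissible Banach space representations of $G=GL_2(\Qp)$ and $H=SL_2(\Qp)$, for all representations with a non-algebraic infinitesimal character (Corollaries \ref{cor:G} and \ref{cor:H}). For algebraic infinitesimal characters we show that the known list is incomplete, and we determine where the missing representations can occur. The prime $p$ is arbitrary, and the coefficient field $E$ is a finite extension of $\Qp$.

Admissible Banach space representations were introduced by Schneider and Teitelbaum \cite{STB}. The \emph{unitary} absolutely irreducible ones are known for both groups. For $G$, they are the constituents of the unitary principal series and the representations $\Pi(V)$ which Colmez attaches to absolutely irreducible two-dimensional representations $V$ of the Galois group of $\Qp$ \cite{Co10,Pa,CDP}. Ban and Strauch \cite{BS} deduced the classification for $H$. Without unitarity, the continuous principal series $\Ind_B^G(\chi)$ are well understood, see \cite{AH} and the references there. For a general $\Pi$ with an infinitesimal character, it is known that the Gelfand--Kirillov dimension is at most one \cite{DPS} and that the space $\Pi^\an$ of locally analytic vectors has finite length \cite{Di}. The methods behind the unitary classification do not apply to such a $\Pi$, because they begin by reducing a $G$-stable lattice modulo $p$.

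We call $\Pi$ \emph{quasi-simple} if $\Pi^\an$ has an infinitesimal character. We call that character \emph{algebraic} if its restriction to $\mathfrak{sl}_2$ is the infinitesimal character of a finite-dimensional representation. On infinite-dimensional absolutely irreducible quasi-simple representations there is an involution $\Pi\mapsto\check\Pi$, defined in \ref{subsec:main}, which sends $\Pi(V)$ to a twist of itself. Our main theorem reads as follows.

\begin{theorem}[Theorem \ref{Main}]\label{MainIntr}
Let $\Pi$ be an absolutely irreducible admissible quasi-simple Banach space representation of $G$. After a finite extension of $E$, one of the following holds.
\begin{enumerate}
\item[(i)] $\Pi$ is a subquotient of a continuous principal series $\Ind_B^G(\chi)$.
\item[(ii)] $\Pi$ is a twist of some $\Pi(V)$ by a character.
\item[(iii)] $\Pi$ or $\check\Pi$ contains a locally algebraic discrete series representation.
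\end{enumerate}
If the infinitesimal character is not algebraic, then (iii) is impossible and in (i) we have $\Pi\cong\Ind_B^G(\chi)$.
\end{theorem}

In particular, an absolutely irreducible admissible representation of $H$ with a non-algebraic infinitesimal character is either a principal series or automatically unitary. In the second case it appears in the list of \cite{BS}.

The proof has three steps. In Section \ref{sec:micro} we microlocalize Iwasawa modules of dimension one. This presents $\Pi$ as a quotient $\cF/M$ of the space of global sections of a $G$-equivariant sheaf on $\bbP^1(\Qp)$. The sections over $\Zp$ form a $(\vp,\Gamma)$-module $D(\Pi)$ over Fontaine's field $\cE$, which need not be \'etale. In the second step we show that $D(\Pi)$ has only one slope (Theorem \ref{thm:pure}). Thus $\Pi$ determines a Galois representation, up to unramified twist. Normalize the central character to be unitary. If the slope is zero, then $\Pi$ is unitary. If not, we may assume by duality that $\vp$ is contracting. In the third step we show that then either $M$ is a subsheaf, which gives (i), or $\Pi$ contains locally analytic vectors with bounded orbits. Such vectors generate a $G$-stable lattice whose reduction cannot be admissible. This forces a subrepresentation of $\Pi^\an$ to embed in infinitely many $\Pi(V)$, and only discrete series do that.

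The sheaf is modelled on Colmez's $D\boxtimes\bbP^1$, with which it agrees in the unitary case. The idea of obtaining $(\vp,\Gamma)$-modules by microlocalization appears, modulo $p$, in \cite{BHHMS}. Lemma \ref{lem:gr} is essentially the comparison of filtrations of \cite{So}, and finiteness over a one-variable subring is also exploited in \cite{Di}. The use of the Casimir operator to control the lower unipotent subgroup is due to Dospinescu \cite{Do}. Lemma \ref{lem:link} uses Pa\v{s}k\=unas' method of injective envelopes \cite{Pa}, and a description of finitely generated smooth representations which is also found in \cite{DEG}.

In the last section we show that case (iii) contains new representations. In contrast with the unitary case, their Galois representations have unbounded dimension.

\begin{theorem}[Theorem \ref{thm:exotic}]
Let $\pi$ be an absolutely irreducible supercuspidal representation of $G$ with trivial central character, and let $m\ge1$. After a finite extension of $E$, there is an absolutely irreducible admissible quasi-simple Banach space representation $\Pi_m\supset\pi$ such that $D(\Pi_m)$ is absolutely irreducible of dimension $2m$. It is neither a twist of a unitary representation nor a subquotient of a principal series.
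\end{theorem}

\begin{remark}
We do not give a complete list of the representations in case (iii), and we do not classify representations without an infinitesimal character. Dospinescu and Schraen \cite{DS} conjectured that every absolutely irreducible admissible representation is quasi-simple, and Fu \cite{Fu} gave a counterexample for the units of a quaternion algebra. Theorem \ref{MainIntr} implies that, without unitarity, the conjecture fails for $GL_2(\Qp)$ itself (Corollary \ref{cor:DS}).
\end{remark}

\subsection{Notation}

Let $\cO$, $\vpi$ and $k$ be the ring of integers, a uniformizer and the residue field of $E$, and let $v$ be the valuation with $v(\vpi)=1$. Let $B$ be the upper triangular subgroup of $G$, $Z$ the center, $K=GL_2(\Zp)$, and $I\subset K$ the subgroup of matrices which are upper triangular modulo $p$. Put
\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bar n(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\qquad \alpha=\begin{pmatrix}p&0\\0&1\end{pmatrix}.
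\]
Let $u^+,h,u^-$ be the standard basis of $\mathfrak{sl}_2$, and let $\Omega=(h-1)^2+4u^+u^-$ be the Casimir element. An infinitesimal character is algebraic exactly when its value on $\Omega$ is the square of a positive integer.

Irreducible means topologically irreducible, and unitary means that the topology is defined by an invariant norm. Banach space representations of $G$ are assumed to have a central character. This is automatic for absolutely irreducible admissible ones. An irreducible admissible Banach or locally analytic representation becomes a finite sum of absolutely irreducible ones over a finite extension of $E$. For both facts see \cite{DS}. A \emph{locally algebraic discrete series} is a twist of $\sigma\otimes\Sym^jE^2$ by a continuous character, where $\sigma$ is the smooth Steinberg representation or a supercuspidal representation.

A \emph{ball} in $\bbP^1=\bbP^1(\Qp)$ is a set $g\Zp$ with $g\in G$. The stabilizer of $\Zp$ is $ZI$. A ball has \emph{level} $j\ge1$ if one can take $g\in K\alpha^j$. The balls of level $j$ are the fibers of $\bbP^1\to\bbP^1(\mathbb Z/p^j)$. For every ball, either the ball or its complement has a level.

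We use the usual rings $\cE^+=\cO[[X]][1/p]\subset\cE^\dagger\subset\cE$ and $\cR^+\subset\cR$ with coefficients in $E$. We write $\cE_S$, and so on, when the variable is $S$. In a $(\vp,\Gamma)$-module the linearization of $\vp$ is bijective, but there is no condition on slopes.

\section{Microlocalization of Banach space representations}\label{sec:micro}

\subsection{Small modules}

A \emph{small module} is the continuous dual $M$ of an admissible Banach space representation of $G$ which has Gelfand--Kirillov dimension at most one and no non-zero finite-dimensional quotient. By a submodule of $M$ we mean a $G$-stable $E[[K]]$-submodule; it is again small. By \cite[Theorem 1.5]{DPS}, every admissible quasi-simple representation of $G$ has dimension at most one.

For $n\ge2$ let $K_n$ be the kernel of $SL_2(\Zp)\to SL_2(\mathbb Z/p^n)$. It is a uniform group with basis
\[
g_1=n(p^n),\qquad g_2=\diag(\exp(p^n),\exp(-p^n)),\qquad g_3=\bar n(p^n).
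\]
Let $J$ be a $G$-conjugate of some $K_n$, with the conjugate basis. Put $\Lambda=\cO[[J]]$ and $b_i=g_i-1$. The graded ring of $\Lambda/\vpi$ for the powers of the maximal ideal is $k[y_1,y_2,y_3]$, where $y_i$ is the symbol of $b_i$. For a finitely generated $\Lambda/\vpi$-module $N$, let $\Ch_J(N)\subset\bbP^2_k$ be the support of $\gr N$. It does not depend on the good filtration, it can only shrink on passing to subquotients, and it is empty exactly when $N$ is finite. For arbitrary $N$ we take the union over finitely generated submodules. We call a $\Lambda$-module \emph{smooth} if each element is killed by a power of the maximal ideal.

Let $M$ be small, and let $L\subset M$ be a finitely generated $\Lambda$-lattice. Then $\Ch_J(L/\vpi)$ is a finite set. For an integer $w\ge2$, filter $\Lambda$ by
\[
v_w\Big(\sum a_\beta b^\beta\Big)=\min_\beta\big(w\,v(a_\beta)+|\beta|\big).
\]
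This is one of the valuations of \cite[\S4]{STD}. Its graded ring is the polynomial ring $k[y_0,y_1,y_2,y_3]$, where $y_0$ is the symbol of $\vpi$. Fix generators of $L$ and give $L$ the quotient filtration.

\begin{lemma}\label{lem:gr}
For all large $w$ we have $\gr_wL=k[y_0]\otimes_k\gr(L/\vpi)$.
\end{lemma}

\begin{proof}
Lift three terms of a graded free resolution of $\gr(L/\vpi)$ to a filtered free resolution of $L/\vpi$. As $L$ is $\vpi$-torsion free, this lifts to a free resolution $F_2\to F_1\to F_0$ of $L$. For large $w$, the terms divisible by $\vpi$ in the two matrices do not contribute to their symbols. So $\gr_wF_\bullet$ is the original graded complex tensored with $k[y_0]$. It is exact in the middle. Hence $F_1\to F_0$ is strict, and $\gr_wL$ is the cokernel of $\gr_wF_1\to\gr_wF_0$.
\end{proof}

From now on $w$ is large. For a non-zero homogeneous $\phi\in k[y_1,y_2,y_3]$, let $\Lambda_{w,\phi}$ be the microlocalization of $\Lambda$ at $\phi$ \cite{AVV}. It is a complete filtered ring, flat over $\Lambda$, and universal for inverting the elements whose symbol is a power of $\phi$. The module $\Lambda_{w,\phi}\otimes_\Lambda L$ is complete, with graded module $(\gr_wL)[1/\phi]$.

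Choose $\phi$ of positive degree which vanishes at no point of $\Ch_J(L/\vpi)$, and lift it to a homogeneous ordered polynomial $S$ in the $b_i$. Put $L_w=\Lambda_{w,\phi}\otimes_\Lambda L$. By Lemma \ref{lem:gr}, $L_w$ is $\vpi$-torsion free and $\vpi$-adically separated, and for $w'\ge w$ the map $L_w\to L_{w'}$ is bijective modulo $\vpi$. So all the $L_w$ have the same $\vpi$-adic completion $\cF^0$. We put
\[
\cF=\cF(M)=\cF^0[1/p],\qquad \cF^\dagger=\bigcup_wL_w[1/p].
\]
The space $\cF$ is a Banach space with unit ball $\cF^0$. Give $\cF^0/\vpi^j$ the topology for which the image of $L$ is compact and open. The inverse limit is the \emph{weak topology} on $\cF^0$.

\begin{lemma}\label{lem:univ}
Let $J'\subset J$ be open, and let $N_1\to N_2$ be a map of $\cO[[J']]$-modules with smooth kernel and cokernel. Then every $\cO[[J']]$-linear map $N_1\to\cF^0/\vpi^j$ factors uniquely through $N_2$. Moreover, $L/\vpi^j\to\cF^0/\vpi^j$ has smooth kernel and cokernel.
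\end{lemma}

\begin{proof}
If $N$ is smooth then $\Lambda_{w,\phi}\otimes_\Lambda N=0$, because $S$ is invertible in $\Lambda_{w,\phi}$. By flatness, $\Ext^i_\Lambda(N,\cF^0/\vpi^j)=0$ for all $i$. Inducing from $J'$ to $J$ gives the same vanishing over $\cO[[J']]$, and the first assertion follows. The second reduces to $j=1$, where the map on graded modules is bijective in large degrees.
\end{proof}

\begin{proposition}\label{prop:F}
Let $M$ be a small module.
\begin{enumerate}
\item[(i)] $\cF(M)$ is independent of all choices and is functorial in $M$. The group $G$ acts on it by bounded, weakly continuous operators.
\item[(ii)] $M$ is finite free over $\cE^+_S$, and $\cF=\cE_S\otimes_{\cE_S^+}M$, $\cF^\dagger=\cE^\dagger_S\otimes_{\cE_S^+}M$.
\item[(iii)] $\Pi_M:=\cF/M$ is an admissible Banach space representation of $G$. Its space of locally analytic vectors is $\cF^\dagger/M$. This is the inductive limit of the Banach spaces $\Pi_{M,w}=L_w[1/p]/M$, with compact transition maps. In particular $\cF^\dagger$ is independent of choices and $G$-stable.
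\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Lemma \ref{lem:univ}, a map between small modules which is linear for the Iwasawa algebra of an open subgroup extends uniquely, whatever choices are made on the two sides. Apply this to the identity, to morphisms, and to the semilinear maps $g\in G$.

(ii) The module $\gr_wL$ is finite over $k[y_0,\phi]$. So $L$ is finite over $\cO[[S]]$, with a good filtration. The microlocalization of $\cO[[S]]$ at $\phi$ is
\[
\cO_{S,w}=\Big\{\sum_{i\in\mathbb Z}a_iS^i \;:\; a_i\in\cO,\ \ w\,v(a_i)+i\deg\phi\to\infty\text{ as }i\to-\infty\Big\}.
\]
The map $\cO_{S,w}\otimes_{\cO[[S]]}L\to L_w$ is bijective on graded modules, hence bijective. This gives the two formulas. The $\cE^+_S$-torsion of $M$ is the kernel of $M\to\cF$. It is finite-dimensional and $G$-stable, hence zero. Finally, $\cE^+_S$ is a principal ideal domain.

(iii) The modules $\cF^0/(L+\vpi^j\cF^0)$ are smooth, and $S$ has finite kernel on them. So $\Pi_M$ is continuous and admissible. In a basis of $M$, the space $\Pi_{M,w}$ consists of tuples of series $\sum_{i>0}a_iS^{-i}$ with $w\,v(a_i)-i\deg\phi\to\infty$. By Amice's theorem, $x\in\Pi_M$ is locally analytic exactly when $\|b^\beta x\|$ decays exponentially in $|\beta|$. This holds on $\Pi_{M,w}$, since $b^\beta$ raises $v_w$ by $|\beta|$. Conversely, it implies that $\|S^ix\|$ decays exponentially, so that $x$ lies in some $\Pi_{M,w}$. The topologies agree by the open mapping theorem.
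\end{proof}

We may and do assume that $L$ is $K$-stable and that $L=M\cap\cF^0$. Indeed, by (ii) the latter module contains $L$ with finite index. Then $K$ preserves $\cF^0$, and it preserves $L_w$ when $J=K_n$.

\subsection{The sheaf on the projective line}

\begin{proposition}\label{prop:sheaf}
There are projectors $1_U$ on $\cF$, for $U\subset\bbP^1$ compact open, which are additive in $U$ and satisfy $1_{\bbP^1}=1$, $1_U1_{U'}=1_{U\cap U'}$ and $g1_Ug^{-1}=1_{gU}$. They have the following properties.
\begin{enumerate}
\item[(i)] They preserve $\cF^0$ and $\cF^\dagger$. They commute with every bounded map $\cF(M)\to\cF(M_1)$ which is linear for the Iwasawa algebra of an open subgroup of $H$.
\item[(ii)] $D^\dagger=1_{\Zp}\cF^\dagger$ is a $(\vp,\Gamma)$-module over $\cE^\dagger$, where $1+X=n(1)$, $\vp=\alpha$ and $\Gamma=\diag(\Zp^\times,1)$. It is spanned by $1_{\Zp}M$, and $D=D(M):=1_{\Zp}\cF$ equals $\cE\otimes D^\dagger$.
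\item[(iii)] Let $J=K_n$ and fix a basis of $D^\dagger$. For large $w$ it is a basis of $D_w=1_{\Zp}L_w[1/p]$ over the ring of bounded analytic functions on $\rho_w\le|X|<1$, where $\rho_w=|\vpi|^{1/(wp^n)}$. On $D_w$, the valuation $v_w$ is equivalent to the Gauss valuation at radius $\rho_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $P\in\Ch_J(L/\vpi)$, choose a homogeneous $\phi_P$ which vanishes at the other points of this set and not at $P$. The map $L_w\to\bigoplus_P\Lambda_{w,\phi\phi_P}\otimes L$ is bijective on graded modules. We obtain a $\Lambda$-linear decomposition $\cF=\bigoplus_P\cF^J_P$, compatible with $\cF^0$ and $L_w$, in which the reduction of $\cF^J_P$ has characteristic variety $\{P\}$. We put $\cF^J_P=0$ for the other closed points $P$.

We use the following observation. A bounded $\Lambda$-linear map to $\cF^J_P$ vanishes if $P$ is not in the characteristic variety of the reduction of its source. Otherwise, scale it to be non-zero modulo $\vpi$. Some finitely generated submodule then has a non-zero finite image, contrary to Lemma \ref{lem:univ}. In particular the decomposition is canonical and is respected by all bounded $\Lambda$-linear maps.

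Let $J=K_n$, and let $\Fil^\bullet$ be the filtration of $\cF^0/\vpi$. Modulo $\vpi$ we have $g_i^p-1=b_i^p$. Using the filtration $\Fil^{p\bullet}$, we see that the reduction of $\cF_P^{K_n}$ has as $K_{n+1}$-characteristic variety the image of $P$ under $[a_i]\mapsto[a_i^p]$. So the summands do not depend on $n$, and neither do the labels of those at $\Fp$-rational points. We write $\cF_P=\cF_P^{K_n}$.

The group $K$ permutes the $\cF_P$ through its adjoint action. Let $P_0$ be the point $y_2=y_3=0$. Its stabilizer in $K$ is that of the ball $p\Zp$, and its orbit consists of points $P_i$, $i\in\bbP^1(\Fp)$. We may therefore define $\cF(g\,p\Zp)=g\cF_{P_0}$ for $g\in G$. We claim that
\begin{equation}\label{eq:refine}
\cF(\Zp)=\bigoplus_{y_1(P)\ne0}\cF_P=\bigoplus_{i=0}^{p-1}n(i)\cF_{P_0}.
\end{equation}
Call the middle space $\cF_1$. It contains the space on the right. The group $J'=\alpha^{-1}K_{n+1}\alpha\subset K_n$ has basis $g_1,g_2^p,g_3^{p^2}$. On the graded module of the reduction of $\cF_1$, the element $y_1$ is bijective. So $\Fil^\bullet$ induces good filtrations over $k[[J']]$ as well, and for these the last two generators of $\gr k[[J']]$ act by zero. By the observation,
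\[
\cF_1\subset\cF^{J'}_{P_0}=\alpha^{-1}\cF_{P_0}=\cF(\Zp).
\]
We now count dimensions. Put $X_n=n(p^n)-1$. If $y_1(P)\ne0$, then $\cF_P$ is finite-dimensional over $\cE_{X_n}$, as one sees on graded modules. Let $d$ be the dimension of $\cF_{P_0}$. The right side of \eqref{eq:refine} has dimension $pd$. The left side has dimension $d$ over $\cE_{X_{n-1}}$, hence dimension $pd$ over $\cE_{X_n}$. This proves \eqref{eq:refine}.

The $K$-conjugates of $y_1$ span the linear forms. So \eqref{eq:refine} shows that $\cF_P=0$ unless $P$ is one of the $P_i$. Thus $\cF$ is the direct sum of the $\cF(U)$ over the balls of level one. By \eqref{eq:refine}, each $\cF(U)$ is the direct sum of the spaces attached to the $p$ maximal proper sub-balls of $U$. This defines the $1_U$. For a ball $U$, the projector $1_U$ comes from the decomposition for an arbitrarily small group $gK_ng^{-1}$, which gives (i).

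Finally, $1_{\Zp}L_w$ has graded module $k[y_0]\otimes\gr(L/\vpi)[1/y_1]$, which is finite free over $k[y_0,y_1^{\pm1}]$. So $1_{\Zp}L_w$ is filtered free over $\cO_{X_n,w}$, on a basis in $1_{\Zp}L$ which does not depend on the large integer $w$. This gives (ii) and (iii). The linearization of $\vp$ is bijective by \eqref{eq:refine}.
\end{proof}

The usual operator $\psi$ on $D$ is $\alpha^{-1}1_{p\Zp}$, and the weak topology on $D$ is the usual one. By (iii), applied to a basis and to its image under $\vp$, we have $\psi(D_{pw})\subset D_w$ for large $w$. We will also use the following identity. For $g\in I$ and $i\in\Zp$ there is $i'\in\Zp$ with
\begin{equation}\label{eq:conj}
g\,n(i)\alpha^j=n(i')\alpha^jg',\qquad g'\in(B\cap I)\,\bar n(p^j\Zp).
\end{equation}
Indeed, choose $i'$ with $g(i+p^j\Zp)=i'+p^j\Zp$. Then $g'$ lies in $I$, and its lower left entry is divisible by $p^j$.

\subsection{Recognizing the sheaf, and duality}

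\begin{lemma}\label{lem:recog}
Let $\cG$ be an $E[G]$-module with a central character and with projectors $e_U$ satisfying the identities of Proposition \ref{prop:sheaf}. Suppose that $e_{\Zp}\cG$ is a $(\vp,\Gamma)$-module over $\cE$, with the formulas of \ref{prop:sheaf}(ii). Suppose also that it has an $I$-stable $\cO_\cE$-lattice on which $I$ acts continuously for the weak topology. Let $\cG^0$ be the sum of the translates of this lattice by $K\alpha$.

Let $M\subset\cG$ be a $G$-stable subspace such that $L=M\cap\cG^0$ is weakly compact and has open image in $\cG^0/\vpi$. Then $M$ is small, $\cG=\cF(M)$, and $e_U=1_U$.
\end{lemma}

\begin{proof}
Since $G$ is generated by $K$ and the normalizer of $I$, it acts on $\cG$ by bounded, weakly continuous operators. The module $\cG^0/\vpi$ is a direct sum of $p+1$ subspaces stable under $K_2$, each finite-dimensional over $k((g-1))$ for some $g\in K_2$. So it has no non-zero smooth submodule, and its compact submodules are finitely generated of dimension at most one. Hence $M$ is small.

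As $\cG^0/(L+\vpi^j\cG^0)$ is smooth, Lemma \ref{lem:univ} gives a $G$-equivariant map $\cG\to\cF$. Its kernel modulo $\vpi$ is smooth, so it is injective. By the same lemma the $e_U$ extend uniquely to $\cF$. They commute with the $1_{U'}$ by \ref{prop:sheaf}(i).

The $\cE$-subspaces $e_{b+\Zp}D$ of $D$, for $b\in\Qp/\Zp$, are independent, so almost all of them vanish. Thus $e_U1_{U'}=0$ for one pair of disjoint balls. As $G$ is transitive on pairs of distinct points of $\bbP^1$, compactness gives $e_U1_{U'}=0$ for all disjoint $U,U'$. So $e_U=1_U$. Finally, $e_{\Zp}\cG$ is an $\cE$-subspace of $D$ containing $1_{\Zp}M$, so it equals $D$.
\end{proof}

The lemma applies to Colmez's exact sequence
\[
0\to\Pi(V)'\otimes\delta\to D(V)\boxtimes_\delta\bbP^1\to\Pi(V)\to0
\]
of \cite{Co10}, see \cite[\S1.3]{CDP}. So our construction extends his.

It also applies to the weak dual $\cF^\vee$ of $\cF=\cF(M)$ and its subspace $\check M:=M^\perp=(\Pi_M)'$. Hence $\check M$ is small and $\cF(\check M)=\cF^\vee$. The representation $\Pi_{\check M}$ is the one whose dual is $M$, so $M\mapsto\check M$ is an involution. The space $D(\check M)$ is the weak dual of $D(M)$, and transposition interchanges $\vp$ and $\psi$. Every representation $\Pi$ with small dual is $\Pi_M$ for a unique $M$, and we put $D(\Pi)=D(M)$.

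Call $M\ne0$ \emph{almost simple} if each non-zero submodule $M_1$ has finite codimension. By \ref{prop:F}(ii), this means that $D(M_1)=D(M)$. If $M$ is almost simple, then so is $\check M$. Otherwise $\check M$ has a non-zero small quotient $M_2$ with $\dim D(M_2)<\dim D(M)$, and then $\check M_2$ is a non-zero submodule of $M$ of infinite codimension.

\subsection{Slopes and principal series}

A $(\vp,\Gamma)$-module $D$ over $\cE$ is \emph{pure of norm} $s$ if, after a finite extension of $E$, it is \'etale for $\vp_0=\lambda^{-1}\vp$, where $|\lambda|=s$. We call it \emph{contracting} if moreover $s<1$. In general $D$ has a canonical increasing filtration whose successive quotients are pure of norms $s_1>\dots>s_l$. This filtration splits after perfection of the residue field \cite[Chapter 14]{Ke10}. Hence
\begin{equation}\label{eq:slopes}
\|\vp^j\|\asymp s_1^{\,j},\qquad \|\psi^j\|\asymp s_l^{-j}.
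\end{equation}

The space $\bigcap_j\vp^jD$ of sections supported at $0$ has $E$-dimension at most $\dim_\cE D$. Indeed, a minimal $\cE$-linear relation among its elements, with one coefficient equal to $1$, has coefficients in $\bigcap_j\vp^j\cE=E$.

\begin{lemma}\label{lem:PS}
Let $M\ne0$ be small, with $D$ pure, and suppose that $1_UM\subset M$ for all $U$. After a finite extension of $E$, the $(\vp,\Gamma)$-module $D$ has a subobject of dimension one, and $\Pi_{\check M}$ has a non-zero map to a continuous principal series.
\end{lemma}

\begin{proof}
Let $D^0$ be an \'etale lattice for $\vp_0$, and put $N=M\cap D^0$. This is a non-zero compact $\cO[[X]]$-module, and $N=\bigoplus_{i=0}^{p-1}(1+X)^i\vp_0N$. So each $\vp_0^jN$ maps onto the non-zero space $N/(\vpi,X)N$. By compactness, so does $\bigcap_j\vp_0^jN$.

Thus the space of elements of $M$ supported at $0$ is non-zero and finite-dimensional. It is stable under the lower triangular group $\overline B$. The elements $\bar n(b)$ act unipotently on it, since they are conjugate to all their non-zero powers. After extending $E$, it therefore contains an eigenvector for $\overline B$. This vector spans a subobject of $D$, and by Frobenius reciprocity it gives the required map.
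\end{proof}

\section{Representations with an infinitesimal character}

In \ref{subsec:pure}--\ref{subsec:link} central characters are unitary. This can always be achieved by a finite extension of $E$ and a twist. We take $J=K_n$, and we call a small module quasi-simple if it is the dual of a quasi-simple representation.

\subsection{Purity}\label{subsec:pure}

\begin{lemma}\label{lem:casimir}
Let $M$ be small and quasi-simple.
\begin{enumerate}
\item[(i)] $\check M$ is quasi-simple, with the same eigenvalue of $\Omega$.
\item[(ii)] If $D_1^\dagger\subset D^\dagger$ is a $(\vp,\Gamma)$-submodule, then $D_1=\cE\otimes D_1^\dagger$ is stable under $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cF_{[w]}$ be the completion of $L_w[1/p]$ for $v_w$. It is a Banach module over the $v_w$-completion of $\Lambda[1/p]$, which contains the distribution algebra $D(J,E)$. The module $D(J,E)\otimes_\Lambda M$ is dual to the locally analytic vectors of $\Pi_{\check M}$ \cite[Theorem 7.1]{STD}, so $\Omega$ acts on it by a scalar. Since $\Omega$ commutes with $S$, and $M[1/S]$ is dense in $\cF_{[w]}$, it acts on $\cF_{[w]}$ by the same scalar. As $\cF_{[w]}$ maps continuously onto $\Pi_{M,w}$, this proves (i).

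For (ii), extend a basis of $D_1^\dagger$ to a basis of $D^\dagger$. For large $w$ it is a basis of $D_{[w]}=1_{\Zp}\cF_{[w]}$ over the ring of analytic functions on the circle $|X|=\rho_w$. This ring is a domain. Let $D_{1,[w]}$ be the span of the basis of $D_1^\dagger$. It is the closure of $D_1^\dagger\cap D_w$, so it is stable under $B\cap J$ and hence under $h$. The operator $u^+=\log(1+X)$ is injective on $D_{[w]}/D_{1,[w]}$. Since $4u^+u^-=\Omega-(h-1)^2$, the space $D_{1,[w]}$ is stable under $u^-$.

For large $j$ we have $\bar n(b)=\exp(bu^-)$ on $\cF_{[w]}$ for all $b\in p^j\Zp$. So $\bar n(p^j\Zp)$ preserves $D_{1,[w]}\cap D_w=D_1^\dagger\cap D_w$, and by density it preserves $D_1$. Now $D_1=\sum_in(i)\alpha^jD_1$, and \eqref{eq:conj} shows that $I$ preserves $D_1$.
\end{proof}

\begin{theorem}\label{thm:pure}
Let $M$ be a quasi-simple small module which is almost simple over every finite extension of $E$. Then $D$ is pure. If its norm is $1$, then $\Pi_M$ is unitary.
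\end{theorem}

\begin{proof}
By \eqref{eq:slopes}, passing to $\check M$ interchanges $s_1$ and $s_l^{-1}$. Put $c=\max(s_1,s_l^{-1})$.

\emph{Step 1: there is $C$ such that $\|g\|\le Cc^j$ on $\cF$ for all $g\in ZK\alpha^jK$.} We may take $g=\alpha^j$. Partition $\bbP^1$ into $p\Zp$, the complement of $p^{-j}\Zp$, and the balls $ap^{-i}(1+p\Zp)$ with $0\le i\le j$ and $0<a<p$. For each of these balls $U$, the levels $r$ of $U$ and $r'$ of $\alpha^jU$ satisfy $r+r'=j+2$. Write $U=\kappa\alpha^r\Zp$ and $\alpha^jU=\kappa'\alpha^{r'}\Zp$ with $\kappa,\kappa'\in K$. Then $\alpha^j\in\kappa'\alpha^{r'}ZI\alpha^{-r}\kappa^{-1}$. So its norm on $1_U\cF$ is at most $\|\vp^{r'}\|\,\|\psi^r\|$, and \eqref{eq:slopes} gives the claim.

Step 1 proves the last assertion of the theorem. For the first, we may assume by duality that $c=s_l^{-1}$, and that $s_l=|\lambda|$ with $\lambda\in E$. Put
\[
M^+=\{m\in M\;:\;\textstyle\sup_{j\ge0}\|\lambda^{-j}\alpha^jm\|<\infty\}.
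\]
This is a module over $\cE^+=E[[n(\Zp)]]$.

\emph{Step 2: $1_{\Zp}M^+\ne0$.} Put $\beta=\lambda\alpha^{-1}$. By Step 1, the sets $\beta^jL$ with $j\ge0$ lie in one weakly compact set. So any weak limit point of a sequence $\beta^jm_j$, with $m_j\in L$ and $j\to\infty$, belongs to $M^+$.

Let $q:D\to D_2$ be the last quotient of the slope filtration. It is \'etale for $\vp_0=\lambda^{-1}\vp$, with left inverse $\psi_0=\lambda\psi$, and
\[
q1_{\Zp}\beta^j=\psi_0^j\,q1_{\Zp}.
\]
Scale an \'etale lattice $D_2^0$ so that it contains $q1_{\Zp}L$ and the image $N$ of this module in $D_2^0/\vpi$ is non-zero. Let $N_0\subset D_2^0/\vpi$ be a $k[[X]]$-lattice with $\vp_0N_0\subset XN_0$. Suppose that $\psi_0^jN\subset N_0$ for all large $j$. Then the formula
\[
x=\sum_{i=0}^{p^j-1}(1+X)^i\vp_0^j\psi_0^j\big((1+X)^{-i}x\big)
\]
gives $N\subset\bigcap_jX^jN_0=0$, a contradiction. So for infinitely many $j$ there is $m_j\in L$ such that the reduction of $q1_{\Zp}\beta^jm_j$ lies outside $N_0$. As $N_0$ is open, a limit point $m\in M^+$ has $1_{\Zp}m\ne0$.

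\emph{Step 3.} Let $D_1^\dagger$ be the set of $x\in D^\dagger$ for which $(\lambda^{-j}\vp^jx)_{j\ge0}$ is bounded in $D$. It is a $(\vp,\Gamma)$-submodule containing $1_{\Zp}M^+$. Since $s_l$ is the smallest norm, $D_1=\cE\otimes D_1^\dagger$ is pure of norm $s_l$. By Lemma \ref{lem:casimir}(ii), the translates $gD_1$ form a $G$-equivariant subsheaf. Let $\cF_1\subset\cF$ be its space of global sections, which is weakly closed.

For $m\in M^+$ and $j\ge0$ we have $1_{p^{-j}\Zp}m=\alpha^{-j}1_{\Zp}\alpha^jm\in\cF_1$. So the image of $M^+$ in $\cF/\cF_1$ consists of sections supported at $\infty$, and it is finite-dimensional. But $M^+$ is infinite-dimensional, since $1_{\Zp}M^+$ is a non-zero $\cE^+$-submodule of $D$. Hence the submodule $M\cap\cF_1$ is non-zero, and so it has finite codimension in $M$. The image of $1_{\Zp}M$ in $D/D_1$ is then a finite-dimensional $\cE^+$-submodule, so it is zero. As $1_{\Zp}M$ spans $D$, we get $D=D_1$.
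\end{proof}

\subsection{Vectors with bounded orbit}

In this subsection $M$ is a quasi-simple small module with $D$ contracting. We write $\Pi=\Pi_M$ and $\Pi_w=\Pi_{M,w}$, and $\bar x$ denotes the image in $\Pi$ of $x\in\cF$.

\begin{lemma}\label{lem:hankel}
For $m\in M$ and $U$ compact open, the $G$-orbit of $\overline{1_Um}$ is bounded.
\end{lemma}

\begin{proof}
We may assume that $U$ is a ball. Write $U=g_0\Zp$. If $gU$ has level $j$, then $gg_0\in K\alpha^jZI$. As the $\|\vp^j\|$ are bounded, $g1_Um$ stays bounded as $g$ runs over the elements for which $gU$ has a level. The same holds for the complementary ball $U^c$. For every $g$, one of $gU$ and $gU^c$ has a level, and $\overline{1_Um}=-\overline{1_{U^c}m}$.
\end{proof}

Let $W\subset\Pi^\an$ be the set of $\bar x$, with $x\in\cF^\dagger$, such that $\overline{1_Ux}$ has bounded orbit for every $U$. By Lemma \ref{lem:hankel} this condition depends only on $\bar x$, and $W$ contains all the vectors $\overline{1_Um}$. Clearly $W$ is $G$-stable.

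\begin{proposition}\label{prop:W}
The space $W$ is closed in $\Pi^\an$. It has an open $G$-stable lattice $\Theta$ which is bounded in $\Pi$ and such that $\Theta/\vpi$ is finitely generated over $k[G]$.
\end{proposition}

\begin{proof}
Let $s:\Pi\to\cF$ be the section given by negative powers of $S$ in a basis of $M$. It maps $\Pi_w$ to $L_w[1/p]$. The operators $T_Ux=\overline{1_Us(x)}$ are bounded on $\Pi$, and they preserve $\Pi^\an$ and $W$. Let $W_w$ be the closure of $W\cap\Pi_w$ in $\Pi_w$, and let $W_w^0$ be its unit ball.

Write the balls of level one as $\gamma_i\Zp$ with $\gamma_i\in K\alpha$, and put $A_i=\gamma_i^{-1}T_{\gamma_i\Zp}$. Then $\sum_i\gamma_iA_i=1$. Since $\psi(D_{pw})\subset D_w$, the operator $A_i$ maps $\Pi_{pw}$ to $\Pi_w$, and it does so continuously by the closed graph theorem. Hence there is $a\in E^\times$, depending on $w$, with
\begin{equation}\label{eq:gen}
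aW^0_{pw}\subset\sum_i\gamma_iW_w^0.
\end{equation}
Choose a non-zero $\epsilon\in\vpi\cO$ such that each $\epsilon\gamma_i$ has norm $<1$ on $\Pi$. As $\Pi_w\to\Pi_{pw}$ is compact, there are $x_1,\dots,x_r\in W\cap W_w^0$ with
\begin{equation}\label{eq:approx}
W_w^0\subset\sum_j\cO x_j+\epsilon aW^0_{pw}\subset\sum_j\cO x_j+\sum_i\epsilon\gamma_iW_w^0.
\end{equation}
Iterating, we find that $W_w^0$ lies in the closure in $\Pi$ of the bounded set $\sum_j\cO[G]x_j$. So $\Theta=\cO[G]W_w^0$ is bounded in $\Pi$.

This holds for all large $w$, so every vector in $\bigcup_wW_w$ has bounded orbit. By the closed graph theorem each $T_U$ maps $\Pi_w$ continuously to some $\Pi_{w'}$, hence it maps $W_w$ to $W_{w'}$. Therefore $W_w\subset W$. Thus $W\cap\Pi_w$ is closed in $\Pi_w$ for all large $w$. In a space of compact type this implies that $W$ is closed and is the inductive limit of the $W_w$. By \eqref{eq:gen} for $w,pw,p^2w,\dots$, the module $\Theta$ is an open lattice in $W$. By \eqref{eq:approx}, the $x_j$ generate $\Theta/\vpi$.
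\end{proof}

\begin{lemma}\label{lem:socle}
After a finite extension of $E$, every non-zero closed subrepresentation of $\Pi^\an$ contains an absolutely irreducible closed subrepresentation.
\end{lemma}

\begin{proof}
This follows from \cite{Di}; here is a direct argument. By Proposition \ref{prop:F}, the dual of $\Pi^\an$ is finite free over $\cR_S^+$, for the transposed action of $S$. Define the rank of a closed subrepresentation as the generic rank of its dual. Inside the given subrepresentation, choose a non-zero closed subrepresentation $W_1$ of minimal rank.

Suppose the rank is positive. Then every non-zero closed subrepresentation of $W_1$ contains the orthogonal of the saturation of $W_1^\perp$. This orthogonal is non-zero, so the intersection of these subrepresentations is irreducible.

Suppose the rank is zero. Then $W_1$ is killed by a non-zero element of $\cR_S^+$, so each $W_1\cap\Pi_w$ is a finite-dimensional representation of $J$. Up to twist, $W_1$ is then $\sigma\otimes\Sym^jE^2$ with $\sigma$ smooth and admissible, and $\sigma$ has an irreducible subrepresentation. In both cases we conclude by extending $E$.
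\end{proof}

\subsection{Lattices with non-admissible reduction}\label{subsec:link}

In this subsection, unitary representations may be defined over finite extensions of $E$, and they are counted up to extension of scalars.

\begin{lemma}\label{lem:link}
Let $\Theta$ be a $\vpi$-torsion free $\cO[G]$-module with a central character, such that $G$ acts smoothly on each $\Theta/\vpi^j$. Suppose that $\Theta/\vpi$ is not admissible, and that it embeds in a finitely generated smooth representation with a central character. Then $\Theta$ has a non-zero $G$-map with bounded image to infinitely many absolutely irreducible admissible unitary Banach space representations.
\end{lemma}

\begin{proof}
We work with smooth representations on torsion $\cO$-modules, with the given central character. For an irreducible representation $\sigma$ of $KZ$, let $\cI(\sigma)$ be its compact induction to $G$, with endomorphism ring $k[T]$. Every non-zero subrepresentation of $\cI(\sigma)$ contains $Q(T)\cI(\sigma)\cong\cI(\sigma)$ for some polynomial $Q\ne0$, and $\cI(\sigma)/Q(T)$ is admissible of finite length \cite{BL,Br}.

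A finitely generated representation has a finite filtration by quotients of various $\cI(\sigma)$. So any subrepresentation $\tau$ of it is finitely generated. Moreover, either $\tau$ is admissible of finite length, or it contains an extension of some $\cI(\sigma)$ by an admissible representation $\tau_0$. The group $\Ext^1_G(\cI(\sigma),\tau_0)=\Ext^1_{KZ}(\sigma,\tau_0)$ is finite, so it is killed by some $Q(T)\ne0$. In the second case $\tau$ therefore contains a copy of $\cI(\sigma)$.

In particular $\Theta/\vpi$ contains some $\cI(\sigma)$. By varying the eigenvalue of $T$ in $\bar k$, we obtain absolutely irreducible quotients of $\cI(\sigma)$ in infinitely many blocks, since blocks are finite. Let $\tau_1$ be one of them, and enlarge $E$ so that $\tau_1$ is defined over $k$. Let $\cJ$ be its injective envelope in the category of smooth representations. As $\cI(\sigma')$ has no irreducible subrepresentation for any $\sigma'$, the previous paragraph shows that $\cJ$ is locally of finite length. So $\cJ$ belongs to the block of $\tau_1$. By \cite[Theorem 1.1 and Corollary 1.5]{PT}, the center $R$ of this block is a complete noetherian local $\cO$-algebra with finite residue field, and the endomorphism ring of a minimal injective cogenerator is finite over $R$. Hence $\cJ[\mathfrak m_R]$ has finite length.

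Put $Y=\varinjlim_j\Hom_G(\Theta/\vpi^j,\cJ)$. As $\cJ$ is injective, $Y$ is non-zero and $\vpi$-divisible. As each $\Theta/\vpi^j$ is finitely generated, $Y$ is $\mathfrak m_R$-power torsion and $Y[\mathfrak m_R]$ is finite. So the Pontryagin dual of $Y$ is a non-zero, $\cO$-flat, finitely generated $R$-module. Such a module has a non-zero quotient which is finite free over $\cO$. Thus $Y$ contains a copy of $E/\cO$ killed by an ideal $\mathfrak a$ with $R/(\mathfrak a,\vpi)$ artinian. This gives a non-zero map
\[
\Theta\longrightarrow\varprojlim_j\cJ[\mathfrak a,\vpi^j],
\]
where the transition maps are multiplication by $\vpi$. The reduction of the target embeds in $\cJ[\mathfrak a,\vpi]$, which has finite length. So the target is the unit ball of an admissible unitary representation of finite length. After extending $E$, the module $\Theta$ maps non-trivially to one of its absolutely irreducible constituents. The reduction of this constituent lies in the block of $\tau_1$, so different blocks give different representations.
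\end{proof}

\begin{lemma}\label{lem:finite}
Let $W_0$ be an absolutely irreducible admissible locally analytic representation of $G$. If $W_0$ embeds in infinitely many absolutely irreducible admissible unitary representations $\Xi$, then it is a locally algebraic discrete series.
\end{lemma}

\begin{proof}
This follows from the known structure of $\Xi^\an$. The representation $W_0$ is a constituent of only finitely many locally analytic principal series \cite{STA}. So all but finitely many $\Xi$ are of the form $\Pi(V)$ \cite[Theorem 1.1]{CDP}.

Suppose that $V$ is trianguline, with parameter $(\delta_1,\delta_2)$. By \cite{Co14,LXZ}, the constituents of $\Xi^\an$ are those of the two principal series attached to $(\delta_1,\delta_2)$ and $(\delta_2,\delta_1)$. So only finitely many parameters occur. A parameter belongs to at most one $V$ which is not a twist of a semistable non-crystalline representation. For the twists of semistable non-crystalline $V$, the same references show that the socle of $\Xi^\an$ is a locally algebraic discrete series of Steinberg type.

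Suppose that $V$ is not trianguline over any extension of $E$. By \cite{Co19}, $\Xi^\an$ is either irreducible, or an extension of an irreducible representation by a locally algebraic discrete series of supercuspidal type. By \cite{CD}, $\Xi$ is the universal unitary completion of $\Xi^\an$. So in the first case $W_0$ determines $\Xi$. In the second case the extension does not split, and $W_0$ is the discrete series.
\end{proof}

\subsection{The main result}\label{subsec:main}

\begin{proposition}\label{prop:contr}
Let $M$ be a quasi-simple small module with unitary central character, such that $\Pi_M$ is absolutely irreducible and $D$ is contracting. If $1_UM\not\subset M$ for some $U$, then, after a finite extension of $E$, the representation $\Pi_M$ contains a locally algebraic discrete series.
\end{proposition}

\begin{proof}
The hypothesis gives $W\ne0$. By Proposition \ref{prop:W} and Lemma \ref{lem:socle}, we may assume that $W$ contains an absolutely irreducible closed subrepresentation $W_0$. Put $\Theta_0=\Theta\cap W_0$. This is an open lattice in $W_0$, so $G$ acts smoothly on each $\Theta_0/\vpi^j$. Also $\Theta_0/\vpi$ embeds in $\Theta/\vpi$.

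The completion of $W_0$ with respect to $\Theta_0$ is a unitary representation with a non-zero continuous map to $\Pi_M$. If it were admissible, this map would have closed image, hence be surjective, and $\Pi_M$ would be unitary. Then $\check M$ and $\cF(\check M)$ would have bounded open $G$-stable lattices, and $D$ would have norm $1$. So $\Theta_0/\vpi$ is not admissible. By Lemma \ref{lem:link}, $W_0$ embeds continuously in infinitely many absolutely irreducible admissible unitary representations. Lemma \ref{lem:finite} concludes the proof.
\end{proof}

Let $\Pi$ be infinite-dimensional, absolutely irreducible, admissible and quasi-simple. Write $\Pi=\Pi_M$, so that $\check M=\Pi'$. Both $M$ and $\check M$ are quasi-simple, and they are almost simple over every finite extension of $E$. So the proper closed subrepresentations of $\Pi_{\check M}$ are finite-dimensional. Their sum is finite-dimensional too, because on $H$ they are sums of copies of a single $\Sym^jE^2$ and $\Pi_{\check M}$ is admissible. We define $\check\Pi$ as the quotient of $\Pi_{\check M}$ by this sum.

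Thus $\check\Pi=\Pi_{M_1}$, where $M_1\subset\cF(\check M)$ contains $\check M$ with finite codimension. It is absolutely irreducible, it has the same eigenvalue of $\Omega$ as $\Pi$, and $D(\check\Pi)$ is dual to $D(\Pi)$. The representation with dual $M_1$ maps onto $\Pi$ with finite-dimensional kernel, so $\Pi\mapsto\check\Pi$ is an involution.

\begin{theorem}\label{Main}
Let $\Pi$ be an absolutely irreducible admissible quasi-simple Banach space representation of $G$. After a finite extension of $E$, one of the following holds.
\begin{enumerate}
\item[(i)] $\Pi$ is a subquotient of a continuous principal series.
\item[(ii)] $\Pi$ is a twist of some $\Pi(V)$ by a character.
\item[(iii)] $\Pi$ or $\check\Pi$ contains a locally algebraic discrete series.
\end{enumerate}
\end{theorem}

\begin{proof}
A finite-dimensional $\Pi$ satisfies (i), since its dual contains an eigenvector for $B$. Otherwise, twist so that the central character is unitary and write $\Pi=\Pi_M$. By Theorem \ref{thm:pure}, $D(\Pi)$ is pure. If its norm is $1$, then $\Pi$ is unitary, and (i) or (ii) holds by \cite[Theorem 1.1]{CDP}.

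If the norm is not $1$, we show that either (iii) holds, or (i) holds for both $\Pi$ and $\check\Pi$. This statement is symmetric in $\Pi$ and $\check\Pi$, so we may assume that $D(\Pi)$ is contracting. If $1_UM\not\subset M$ for some $U$, Proposition \ref{prop:contr} gives (iii). Otherwise $M$ and $\check M=M^\perp$ are stable under all $1_U$. By Lemma \ref{lem:PS}, both $\Pi_M$ and $\Pi_{\check M}$ then have non-zero maps to principal series. Every non-zero quotient of $\Pi_{\check M}$ maps onto $\check\Pi$, so (i) holds for $\Pi$ and for $\check\Pi$.
\end{proof}

\subsection{Classification}

Principal series are quasi-simple. So is $\Pi(V)$, on which $\Omega$ acts by the square of the difference of the Sen weights of $V$ \cite{Do}.

\begin{corollary}\label{cor:G}
Up to finite extensions of $E$, the absolutely irreducible admissible Banach space representations of $G$ with a given non-algebraic infinitesimal character are exactly the principal series $\Ind_B^G(\chi)$ and the twists of the representations $\Pi(V)$ which have that character.
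\end{corollary}

\begin{proof}
In case (iii) of Theorem \ref{Main} the infinitesimal character is algebraic. A principal series with non-algebraic infinitesimal character is absolutely irreducible, because its dense subspace of locally analytic vectors is \cite{STA}.
\end{proof}

\begin{corollary}\label{cor:H}
Let $\pi$ be an absolutely irreducible admissible Banach space representation of $H$ with a non-algebraic infinitesimal character. After a finite extension of $E$, either $\pi\cong\Ind^H_{B\cap H}(\chi)$ for a continuous character $\chi$, or $\pi$ is unitary and is a direct summand of some $\Pi(V)|_H$. In the second case $\pi$ determines the projective representation attached to $V$.
\end{corollary}

\begin{proof}
Extend $\pi$ to $ZH$ by a smooth character of $Z$. By \cite[\S2.1]{BS}, there is an irreducible admissible representation $\Pi$ of $G$ whose restriction to $ZH$ is a finite direct sum of conjugates of $\pi$, with $\pi$ among them. After extending $E$, we may take $\Pi$ absolutely irreducible. It is quasi-simple, so Corollary \ref{cor:G} applies. An irreducible principal series of $G$ restricts to an irreducible principal series of $H$ \cite[\S2.3]{BS}. The last assertion is proved in \cite[\S3.4]{BS}.
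\end{proof}

\begin{corollary}\label{cor:DS}
Suppose that the difference $\kappa$ of the Sen weights of $V$ is not an integer. Then no absolutely irreducible closed subrepresentation $\Pi$ of $\Pi(V)\otimes E^2$ is quasi-simple. In particular, $G$ has absolutely irreducible admissible Banach space representations without an infinitesimal character.
\end{corollary}

\begin{proof}
Such a $\Pi$ exists after extending $E$, since admissible representations satisfy the descending chain condition. On $\Pi(V)^\an\otimes E^2$ we have the classical identity
\[
\big(\Omega-(\kappa+1)^2\big)\big(\Omega-(\kappa-1)^2\big)=0.
\]
So if $\Pi$ were quasi-simple, Corollary \ref{cor:G} would apply to it. Every non-zero vector of $\Pi(V)\otimes E^2$ has unbounded orbit under $\diag(p,p^{-1})^{\mathbb Z}$, so $\Pi$ is not a twist of a unitary representation. Suppose that $\Pi$ is a principal series. Then $\Pi\otimes(E^2)^*$ is an extension of two irreducible principal series, and it has a non-zero map to $\Pi(V)$. So $\Pi(V)$ is a principal series, necessarily induced from a unitary character. This contradicts \cite[Theorem 1.1]{CDP}.
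\end{proof}

\section{Non-unitary completions of supercuspidal representations}

\subsection{A stable $(\vp,\Gamma)$-module}

Let $\pi$ be an absolutely irreducible supercuspidal representation of $G$ with trivial central character, and let $E$ be sufficiently large. Put $t=\log(1+X)$, and let $\nabla$ denote the action of the Lie algebra of $\Gamma$. We normalize degrees of $(\vp,\Gamma)$-modules over $\cR$ by $\deg(t\cR)=1$. We use the following results, for which we refer to \cite[Chapters V and VI]{Co10}, \cite[Theorem 1.3]{CDP}, \cite{Do} and \cite[\S8]{DLB}.

\begin{enumerate}
\item[(a)] There are pairwise non-isomorphic, absolutely irreducible, non-trianguline de Rham representations $V_\cL$, $\cL\in\bbP^1(E)$, such that $\pi$ is the space of locally algebraic vectors of $\Pi(V_\cL)$. Their $(\vp,\Gamma)$-modules $\Delta_\cL$ over $\cR$ satisfy $tN\subset\Delta_\cL\subset N$. Here $N$ is a $(\vp,\Gamma)$-module of degree $-1$, independent of $\cL$, with $\nabla N\subset tN$.
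\item[(b)] There is an exact sequence of topological $G$-modules
\[
0\to(\Pi(V_\cL)^\an)'\to\Delta_\cL\boxtimes\bbP^1\to\Pi(V_\cL)^\an\to0.
\]
On $\Delta_\cL$ we have $u^+=t$, $h=2\nabla$ and $u^-=-t^{-1}\nabla(\nabla-1)$.
\item[(c)] $tN\boxtimes\bbP^1$ is a $G$-stable subspace of $\Delta_\cL\boxtimes\bbP^1$ containing $(\Pi(V_\cL)^\an/\pi)'$. Neither the action of $G$ on $tN\boxtimes\bbP^1$ nor the subspace $(\Pi(V_\cL)^\an/\pi)'$ of it depends on $\cL$.
\end{enumerate}

Fix $m\ge1$ and distinct points $\cL_0,\dots,\cL_m$. Write $V_i$ and $\Delta_i$ for the corresponding objects, and let $\Delta$ be the kernel of the sum map $\bigoplus_{i=0}^m\Delta_i\to N$. Assume that $E$ contains $\lambda$ with $\lambda^{2m}=p$.

\begin{lemma}\label{lem:stable}
We have $\Delta=\cR\otimes D^\dagger$, where $D^\dagger$ is a $(\vp,\Gamma)$-module of dimension $2m$ over $\cE^\dagger$ which is \'etale for $\vp_0=\lambda^{-1}\vp$. The module $D=\cE\otimes D^\dagger$ is absolutely irreducible.
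\end{lemma}

\begin{proof}
Passing to a proper $(\vp,\Gamma)$-submodule of the same rank multiplies the determinant by a positive power of $t$. So it raises the degree by a positive integer. Hence $\Delta_0+\Delta_1=N$, and $\Delta$ has rank $2m$ and degree $1$.

Let $\Delta'\subset\Delta$ be a non-zero $(\vp,\Gamma)$-submodule. It has a filtration whose quotients are submodules of the $\Delta_i$. These have rank $0$ or $2$, as $V_i$ is not trianguline. So $\deg\Delta'$ is a non-negative integer. If it were zero, then $\Delta'$ would be \'etale. It would correspond to a subrepresentation of $\bigoplus V_i$, and so contain some $\Delta_i$. This is impossible, as $\Delta_i\to N$ is injective. Hence $\deg\Delta'\ge1$, and every non-zero submodule of smaller rank has slope greater than $1/2m$.

The first assertion now follows from Kedlaya's slope filtration theorem \cite{Ke08}. A proper non-zero subobject of $D$ would be \'etale for $\vp_0$, hence overconvergent. It would give a submodule of $\Delta$ of smaller rank and slope $1/2m$. The argument applies over any finite extension of $E$.
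\end{proof}

\subsection{The completions}

\begin{theorem}\label{thm:exotic}
There is an absolutely irreducible admissible Banach space representation $\Pi_m$ of $G$, with trivial central and infinitesimal characters, such that $D(\Pi_m)=D$. It contains $\pi$. It is neither a twist of a unitary representation nor a subquotient of a principal series.
\end{theorem}

\begin{proof}
Put $\Xi=\bigoplus_i\Pi(V_i)$ and $\cF^\rig=\bigoplus_i\Delta_i\boxtimes\bbP^1$, and let $\cM_\Xi=(\Xi^\an)'\subset\cF^\rig$. By Lemma \ref{lem:recog}, the results of Section \ref{sec:micro} apply to Colmez's sheaf for $\Xi$. Let $\cF_w^\rig$ be the Fr\'echet completion of the corresponding module $L_w[1/p]$ for the valuations $v_{w'}$, $w'\ge w$. Then $\cF^\rig=\bigcup_w\cF^\rig_w$ by \ref{prop:sheaf}(iii). By Proposition \ref{prop:F}, the nuclear Fr\'echet space $\cM_\Xi$ is closed in $\cF_w^\rig$, and the quotient is a Banach space.

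\emph{Step 1: the subsheaf attached to $\Delta$.} By (a) and (b), $\mathfrak{sl}_2$ maps each $\Delta_i\boxtimes\bbP^1$ into $tN\boxtimes\bbP^1$. By (c), the map
\[
\theta:\cF^\rig\to\Hom(\mathfrak{sl}_2,\,tN\boxtimes\bbP^1),\qquad\theta\big((x_i)_i\big)(u)=\sum_iux_i,
\]
is a continuous $G$-equivariant map of sheaves. Let $\cG^\rig$ be its kernel. By the formulas in (b), the sections of $\cG^\rig$ over $\Zp$ form $\Delta$. Put $\cG_w=\cG^\rig\cap\cF^\rig_w$ and $\cM=\cG^\rig\cap\cM_\Xi$.

As $\mathfrak{sl}_2$ kills $\pi$, assertion (c) shows that $\theta$ maps $\cM_\Xi$ into the coadmissible module $\Hom(\mathfrak{sl}_2,(\Pi(V_0)^\an/\pi)')$. A continuous equivariant map of coadmissible modules has closed image \cite{STD}. So $\cG^\rig+\cM_\Xi=\theta^{-1}(\theta\cM_\Xi)$ is closed in $\cF^\rig$. Hence $\cG_w/\cM$ is a Banach space for large $w$.

\emph{Step 2: $I$ preserves $D^\dagger$ and its norm.} Fix a basis of an \'etale lattice of $D^\dagger$. Let $D^0\subset D$ be the lattice it spans, and let $\|\cdot\|_\rho$ be the resulting Gauss norm on $\Delta$ at $|X|=\rho$. An element $x\in\Delta$ lies in $D^\dagger$ exactly when $\|x\|_{\rho^{1/p^j}}$ is bounded in $j$. In that case the limit is the norm $\|x\|$ defined by $D^0$.

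The matrices of $\vp_0$ and of $\Gamma$ have integral overconvergent entries, and so do their inverses. Hence there is $C$ with the following two properties, for all $\rho$ close to $1$. First, the elements of $B\cap I$ have norm at most $\rho^{-C}$ for $\|\cdot\|_\rho$. Second, for all $j$,
\[
\rho^{C}\max_i\|x_i\|_\rho\le\Big\|\sum_{i=0}^{p^j-1}n(i)\vp_0^jx_i\Big\|_{\rho^{1/p^j}}\le\rho^{-C}\max_i\|x_i\|_\rho.
\]
(For the second, iterate the case $j=1$; the exponents form a geometric series.)

Take $\rho=\rho_w$. As in the proof of Lemma \ref{lem:casimir}, $\bar n(b)$ tends to $1$ in operator norm for $\|\cdot\|_\rho$ as $b\to0$. So $\bar n(p^j\Zp)$ acts isometrically for large $j$. By \eqref{eq:conj}, for $g\in I$ and large $j$,
\[
\|gx\|_{\rho^{1/p^j}}\le\rho^{-3C}\|x\|_{\rho^{1/p^j}}.
\]
Let $j\to\infty$ and then $\rho\to1$. We find that $I$ preserves $D^\dagger$ and acts on it isometrically. So $I$ acts on $D^0$. This action is weakly continuous, because the weak topology of $D^0/\vpi^j$ is the quotient of the Fr\'echet topology on the integral elements of $D^\dagger\cap\cG_w$.

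Thus the translates of $D^\dagger$ form a $G$-equivariant subsheaf, with global sections $\cG^\dagger\subset\cG^\rig$. Its $\vpi$-adic completion $\cG$ satisfies the hypotheses of Lemma \ref{lem:recog}.

\emph{Step 3: the module $M=\cM\cap\cG^\dagger$.} Use the balls of level one and the chosen basis to identify $\cG_{pw}$ with the space of $a$-tuples of analytic functions on $\rho_w\le|X|<1$, where $a=2m(p+1)$. Then $\cG^0=\cO_\cE^a$. Separating non-negative and negative powers of $X$ gives $\cG_{pw}=\cG^+\oplus\cG^-$, where $\cG^+=(\cR^+)^a$ and $\cG^-$ is a Banach space.

Let $q$ be the map onto the Banach space $Q=\cG_{pw}/\cM$. It is open, and its restriction to the nuclear space $\cG^+$ is compact. So the unit ball of $Q$ satisfies $Q^0\subset q(A)+F+\vpi Q^0$, with $A\subset\cG^-$ a bounded lattice and $F$ a finitely generated $\cO$-module. Iterating, we see that $q(\cG^-)$ has finite codimension in $Q$, and hence is closed. The kernel $\cM\cap\cG^-$ is both Banach and nuclear, so it is finite-dimensional. Therefore
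\[
\cM=(\cM\cap\cG^-)\oplus\{x+\tau(x)\;:\;x\in\cG_1^+\},
\]
where $\cG_1^+\subset\cG^+$ is closed of finite codimension and $\tau:\cG_1^+\to\cG^-$ is continuous.

An element of $\cM$ lies in $M$ exactly when its component $x$ lies in $(\cE^+)^a$. The module $\cO[[X]]^a\cap\cG_1^+$ is compact and has finite corank over $\cO$ in $\cO[[X]]^a$. On it, $\tau$ is continuous for the norm of $\cG$. It follows that $M\cap\cG^0$ is weakly compact. Its image in $\cG^0/\vpi=k((X))^a$ contains the reductions of all $x\in\cO[[X]]^a\cap\cG_1^+$ with $\|\tau(x)\|<1$, so this image is open. By Lemma \ref{lem:recog}, $M$ is small and $\cF(M)=\cG$. Put $\Pi_m=\Pi_M$.

\emph{Step 4: conclusion.} By \ref{prop:sheaf}(ii), the overconvergent module attached to $M$ is spanned by $1_{\Zp}M$, so it is our $D^\dagger$. Hence $\Pi_m^\an=\cG^\dagger/M$, and this space embeds continuously and equivariantly in $\Xi^\an$. So $\Pi_m$ has trivial central and infinitesimal characters, and it has no non-zero finite-dimensional subrepresentation. As $D$ is absolutely irreducible, $M$ and $\check M$ are almost simple over every finite extension of $E$. Therefore $\Pi_m$ is absolutely irreducible.

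The module $D$ is contracting and the central character is trivial, so no twist of $\Pi_m$ is unitary. By Lemma \ref{lem:PS} and the absolute irreducibility of $D$, the module $M$ is not stable under all $1_U$. By Proposition \ref{prop:contr}, $\Pi_m$ contains a locally algebraic discrete series over a finite extension of $E$. This embeds in $\Xi$, so it is $\pi$, and the inclusion $\pi\subset\Pi_m$ descends to $E$. Finally, a supercuspidal representation is not a constituent of a locally analytic principal series. So $\Pi_m$ is not a subquotient of a continuous principal series.
\end{proof}

\end{document}
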